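\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\alg{{\tt FactorLinear}}
\def\unpin{{\tt Unpin}}
\def\expel{{\tt Expel}}
\def\gauge{{\tt Gauge}}
\def\ex{{\mathbb E}}
\def\pr{{\mathbb P}}
\def\eps{\varepsilon}

\title{Uniform generation of spanning regular subgraphs\\ in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H_n$ be a regular graph on $n$ vertices whose complement has degree $\Delta$. We give an algorithm which outputs an exactly uniform $d$-factor of $H_n$ in expected time $O(dn)$, after preprocessing the forbidden edges in linear expected time. It applies for every $d$, provided that $\Delta\le(1/2-\eps)n$ for some fixed $\eps>0$. The constant $1/2$ is best possible. The exact sampler of Gao and Greenhill requires $d^2+\Delta^2=o(n)$, and its runtime bound has order at least $(d+\Delta)^4n$.

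Taking $H_n=K_n$, we generate uniformly random $d$-regular graphs in expected time $O(dn)$ for all $d$. Linear time was previously known for $d=O(n^{1/3})$. The algorithm also handles nearly regular dense expanders, and in particular arbitrary sets of forbidden edges whose maximum degree is a small constant times $n$.
\end{abstract}

\section{Introduction}

The simplest way to generate a uniformly random $d$-regular graph on $n$ vertices is to run the pairing model~\cite{BC,B} until it gives a simple graph. This takes linear expected time when $d$ is bounded. McKay and Wormald~\cite{MW} repaired the pairing with switchings, and obtained expected time $O(d^3n)$ for $d=O(n^{1/3})$. Gao and Wormald~\cite{GW} extended the range to $d=o(\sqrt n)$. In that range, Arman, Gao and Wormald~\cite{AGW} reduced the expected time to $O(dn+d^4)$, which is linear in the size of the output when $d=O(n^{1/3})$.

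Markov chains reach larger degrees, but with much larger runtime bounds. Polynomial-time approximate samplers for all regular degree sequences were given by Jerrum and Sinclair~\cite{JS} and by Cooper, Dyer and Greenhill~\cite{CDG}. Robertson~\cite{R} recently bounded the mixing time of the switch chain by $O(d^3n\log n)$, for $d$ up to a constant times $n^{1/7}$. A preprint of OpenAI~\cite{O1} gives the bound $2n^8$ for every degree sequence, and derives an exact sampler with polynomial expected runtime. A general method for converting rapidly mixing chains into exact samplers is due to G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP}.

We consider the more general problem of generating a $d$-factor, that is, a $d$-regular spanning subgraph, of a given \emph{host graph} $H_n$ on $n$ vertices. The edges of the complement $\overline{H_n}$ are \emph{forbidden}, and we write $\Delta$ for the maximum degree of $\overline{H_n}$. The chain of~\cite{JS} samples approximately in polynomial time when $d+\Delta$ is at most about $n/2$, and a second preprint of OpenAI~\cite{O2} gives a polynomial-time approximate sampler for arbitrary hosts.

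Fast algorithms are known only in much smaller ranges. Gao and Greenhill~\cite{GG} gave an exact sampler for arbitrary hosts, with expected time $O((d+\Delta)^3n)$ when $(d+\Delta)d\Delta=o(n)$. Their main result is an exact sampler for regular hosts with $d^2+\Delta^2=o(n)$, whose expected time is
\[
O\big((d+\Delta)^4(n+\Delta^3)+(d+\Delta)^8d^2\Delta^2/n+(d+\Delta)^{10}d^2\Delta^3/n^2\big).
\]
In the same range they achieved time $O(dn)$ by allowing an $o(1)$ error in total variation. Kryven, Versendaal and de Vries~\cite{KVV} gave an asymptotically uniform sampler for irregular degree sequences with $m$ edges, which allows degrees and forbidden degrees of order $m^{1/4}/\log m$.

We describe an algorithm, \alg, which is exactly uniform, runs in linear expected time, and allows both $d$ and $\Delta$ to be linear in $n$. Throughout, $d\ge1$, the product $dn$ is even, and $n$ is sufficiently large in terms of a fixed $\eps>0$. Implied constants depend only on $\eps$. The input is the list of forbidden edges. We charge unit time for a memory access, an arithmetic operation, the choice of a uniformly random integer from an interval, or the toss of a coin with given rational bias.

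\begin{theorem}\label{thm:main}
Let $H_n$ be an $(n-1-\Delta)$-regular graph on $n$ vertices with $\Delta\le(1/2-\eps)n$, and let $d\le n-1-\Delta$. After preprocessing $H_n$ once, in expected time $O((\Delta+1)n)$, the algorithm \alg\ generates an exactly uniform $d$-factor of $H_n$ in expected time $O(dn)$.
\end{theorem}

The output has $dn/2$ edges, so the runtime is optimal up to a constant factor. The statement fails for $\Delta=n/2$, since two disjoint cliques of odd order $n/2$ have no $d$-factor when $d$ is odd. To our knowledge, even the case $\Delta=0$ is new.

\begin{corollary}
For every $d\le n-1$, a uniformly random $d$-regular graph on $n$ vertices can be generated in expected time $O(dn)$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a result which does not need exact regularity. Let $\Pi$ be the $n\times n$ matrix with all entries $1/n$. For a graph $H$ with adjacency matrix $A_H$, define
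\[
\lambda(H)=\|(I-\Pi)A_H(I-\Pi)\|,
\]
where $\|\cdot\|$ is the Euclidean operator norm. If $H$ is regular then this is the largest absolute value of a nontrivial eigenvalue. Since $A_{H_n}=n\Pi-I-A_{\overline{H_n}}$, we always have
\begin{equation}\label{eq:lambda}
\lambda(H_n)\le\Delta+1.
\end{equation}

\begin{theorem}\label{thm:general}
For every $\eps>0$ there is $\xi>0$ with the following property. Suppose that all degrees of $H_n$ lie in $[r,r+\xi n]$, and that
\[
\max\{\lambda(H_n),\,d\}\le r-\eps n.
\]
After preprocessing $H_n$ once, in expected time $O((\Delta+1)n)$, the algorithm \alg\ generates an exactly uniform $d$-factor of $H_n$ in expected time $O(dn)$.
\end{theorem}

By~\eqref{eq:lambda}, this covers \emph{every} host for which $\Delta/n$ is below a small constant, as long as $d/n$ is bounded away from $1$. It also covers regular expanders of any constant density.

\medskip
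\noindent\emph{Remark:} The implied constants are very large, and we make no claim that the algorithm is practical. Hosts whose degrees are far from equal are not treated.
\medskip

Section~\ref{sec:frame} sets up the framework and explains where its ingredients come from. The switchings are defined in Section~\ref{sec:switch}, the main subroutine in Section~\ref{sec:unpin}, and \alg\ in Section~\ref{sec:alg}. The proof of the key lemma is deferred to Section~\ref{sec:deferred}.

\section{The framework for uniform generation}\label{sec:frame}

The algorithms of~\cite{MW,GW,AGW,GG} correct the bias of a switching by an \emph{f-rejection} before it and a \emph{b-rejection} after it. Any rejection causes a restart. Hence the rejection probability in a step can be at most about the reciprocal of the number of steps, and this is what restricts $d$ and $\Delta$.

We allow a small constant rejection probability, but decide on each rejection by inspecting only a few edges. A rejected graph is then still uniform, conditional on the status of those edges. We keep the graph and remove these conditions one at a time. This is the randomness recycler principle of Fill and Huber~\cite{FH}; a similar invariant is used for spin systems by Feng, Guo and Yin~\cite{FGY}. The main work is to make the expected number of new conditions in a step less than one. We use long switchings, for which the rejection probability is exponentially small in the length, while the number of edges inspected grows only polynomially.

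\subsection{Instances and pins}

Let $V=\{1,\ldots,n\}$. An \emph{instance} consists of a graph $H$ on $V$ and a sequence $(d_x)_{x\in V}$. A \emph{factor} is a spanning subgraph of $H$ with these degrees. Both $H$ and the degrees will change during the algorithm. Given constants $\gamma,\eta\in(0,1)$, we call the instance \emph{balanced}, with parameters $a\in[1,n]$ and $b\in[\gamma n,n]$, if
\begin{gather}
(1-\eta)a\le d_x\le a,\qquad (1-\eta)b\le\deg_H(x)-d_x\le b\qquad(x\in V),\label{eq:degrees}\\
\lambda(H)\le(1-\gamma)(a+b).\label{eq:gap}
\end{gather}

A \emph{pin} is a pair $(e,c)$ with $e\in E(H)$ and $c\in\{0,1\}$. A factor $G$ \emph{agrees} with $(e,1)$ if $e\in G$, and with $(e,0)$ if $e\notin G$. The algorithm keeps a stack $S$ of pins on distinct edges, which are said to be \emph{pinned}. Let $\Omega(S)$ be the set of factors which agree with all pins in $S$. The stack is \emph{short} if $|S|\le n^{2/3}$.

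\subsection{Local procedures}

A \emph{probe} of a factor $G\in\Omega(S)$ is one of the following operations:
\begin{itemize}
\item ask whether a given edge of $H$ belongs to $G$;
\item obtain a uniformly random edge of $G$ at a given vertex;
\item obtain a uniformly random unpinned edge of $G$ at a given vertex which has such an edge.
\end{itemize}
In each case the answer is a pin with which $G$ agrees. A \emph{local procedure} is a randomised procedure which knows the instance and the stack, but has access to $G$ only through probes. Its \emph{transcript} lists its probes, their answers and its output.

\begin{lemma}\label{lem:local}
Fix the instance, the stack $S$, a local procedure and a transcript $\tau$. The probability of $\tau$ is the same for all $G\in\Omega(S)$ which agree with the pins in $\tau$, and is zero for all other $G\in\Omega(S)$.
\end{lemma}

\begin{proof}
Condition on the internal random choices of the procedure, so that each probe and the output are determined by the earlier answers. An answer with which $G$ disagrees has probability zero. Any other answer has probability $1$, or $1/d_x$, or the reciprocal of the number of unpinned edges of $G$ at $x$, according to the type of probe. These numbers are determined by the instance and $S$.
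\end{proof}

We store the edges of $G$ at each vertex in an array, with the pinned ones first. We also keep an array of the vertices which meet a pinned edge, and the number of pins at each vertex. Status and array positions are recorded in tables, which need not be initialised~\cite[Exercise~2.12]{AHU}. Then a probe, an edge change, a push or a pop takes $O(1)$ time. We assume that $a$, $b$, adjacency in $H$ and degrees in $H$ are available in $O(1)$ time. This is checked in Section~\ref{sec:alg}.

A procedure has \emph{cost} at most $T$ if, on every input, its runtime has fourth moment at most $T^4$. Costs of consecutive procedures add, by Minkowski's inequality. Suppose that a procedure of cost at most $T$ is called $N$ times, where the decision to make each call precedes that call. Then the same inequality bounds the total cost by
\begin{equation}\label{eq:cost}
T\sum_{i\ge1}\pr(N\ge i)^{1/4}.
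\end{equation}
A \emph{$(\beta,T)$-estimator} for a quantity $h(G)$ is a local procedure of cost at most $T$ whose output, for every $G\in\Omega(S)$, lies in $[-\beta,\beta]$ and has expectation $h(G)$.

Finally, a \emph{draw from} a nonempty set $U\subseteq V$ is the following local procedure. Choose $z\in U$ uniformly. With probability $1-d_z/a$ the draw fails. Otherwise, probe for a random edge $zz'$ of $G$ and return $(z,z')$. Each directed edge of $G$ with tail in $U$ is returned with probability $1/(a|U|)$.

\section{The switchings}\label{sec:switch}

A \emph{$j$-walk} from $x$ to $y$ for a factor $G$ is a sequence $x=z_0,z_1,\ldots,z_{2j+1}=y$ such that
\[
z_{2i}z_{2i+1}\in E(H)\setminus E(G)\quad(0\le i\le j),\qquad z_{2i-1}z_{2i}\in E(G)\quad(1\le i\le j).
\]
For $Z\subseteq E(H)$, the walk is \emph{$Z$-valid} if its $2j+1$ edges are distinct and lie outside $Z$. Vertices may repeat, and $x=y$ is allowed. Define
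\[
W_j(G;x,y,Z)=\frac{n}{a^jb^{j+1}}\,\big|\{\text{$Z$-valid $j$-walks from $x$ to $y$ for $G$}\}\big|.
\]
The next lemma says that a suitable average of these counts is close to $1$ for every factor, and that the error can be estimated locally. It is proved in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:key}
For every rational $\gamma\in(0,1)$ there are rationals $\eta,\delta\in(0,1)$, integers $\ell,T$, and nonnegative rationals $\phi_2,\ldots,\phi_\ell$ with sum $1$, such that
\begin{equation}\label{eq:constants}
T\ge2\ell+2,\qquad \delta T\le1/30,
\end{equation}
and the following holds for large $n$. Take a balanced instance and a short stack, and let $Z$ consist of the pinned edges and at most two other given edges. Then for all $x,y\in V$ and $i\in\{0,1\}$, the quantity
\[
\sum_{j=2}^{\ell}\phi_j\,W_{j-i}(G;x,y,Z)-1
\]
has a $(\delta,T)$-estimator.
\end{lemma}

In this section and the next, we fix these constants and a balanced instance. Note that $\delta<1/3$.

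Let $S$ be a short nonempty stack with $\Omega(S)\ne\emptyset$, whose top pin is on the edge $e=uv$, where $u<v$. Let $Z$ be the set of pinned edges, including $e$, and let $S^-$ be the stack without its top pin. Write $\Omega(S^-)=\Omega_0\cup\Omega_1$, where the members of $\Omega_c$ agree with $(e,c)$.

Let $G_1\in\Omega_1$ and let $\omega$ be a $Z$-valid $j$-walk from $u$ to $v$ for $G_1$, where $2\le j\le\ell$. Together with $e$ it forms a closed alternating trail. Changing the status of every edge of this trail gives a factor $G_0\in\Omega_0$. We call $\omega$ a \emph{switching} for $G_1$, and also for $G_0$. \emph{Performing} it turns either graph into the other. Its \emph{weight} is
\[
w(\omega)=\frac{\phi_j\,n}{a^jb^{j+1}}.
\]
For $j=2,3$ these are versions of the 3-edge and 4-edge switchings of~\cite{GG}, where the idea of letting the neighbours of $u$ and $v$ coincide is credited to McKay.

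Let $d_x'$ be $d_x$ minus the number of edges at $x$ which $S^-$ pins as present, and put
\[
\kappa_1=1,\qquad\kappa_0=\frac{d_u'd_v'}{ab}.
\]
If $\kappa_0=0$ then $\Omega_1=\emptyset$. If $\kappa_0>0$ then, for $G\in\Omega_c$, define $f(G)$ so that the total weight of the switchings for $G$ is $\kappa_cf(G)$.

\begin{lemma}\label{lem:switch}
Suppose that $\kappa_0>0$. Let $G\in\Omega_c$, and let the top pin be $(e,c)$.
\begin{enumerate}
\item[\rm(a)] We have $|f(G)-1|\le\delta$. There is a local procedure \gauge\ which answers ``high'' with probability $\theta(G)=(f(G)-1+\delta)/(2\delta)$, and ``low'' otherwise. It has cost $O(1)$ and makes at most $2T$ probes in expectation.
\item[\rm(b)] In expected time $O(1)$ we can choose a switching for $G$ so that each $\omega$ has probability $w(\omega)/(\kappa_cf(G))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c=1$ then $f(G)=\sum_j\phi_jW_j(G;u,v,Z)$. If $c=0$ then a switching consists of unpinned edges $ux$ and $vy$ of $G$, together with a $(Z\cup\{ux,vy\})$-valid $(j-1)$-walk from $x$ to $y$. The edges $ux$ and $vy$ are automatically distinct, since $uv\notin G$. Hence in this case
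\[
f(G)=\frac1{d_u'd_v'}\sum_{ux,\,vy}\ \sum_j\phi_j\,W_{j-1}(G;x,y,Z\cup\{ux,vy\}),
\]
and a uniformly random term of the outer sum can be selected with two probes. In both cases, Lemma~\ref{lem:key} gives a random $Y\in[-\delta,\delta]$ with mean $f(G)-1$, using at most $T+2\le2T$ probes in expectation. Answering ``high'' with probability $(Y+\delta)/(2\delta)$ proves (a).

For (b), repeat the following trial until it succeeds. Choose $j$ with probability $\phi_j$. If $c=1$, obtain the $j$ edges of $G$ in the walk by $j$ draws from $V$. If $c=0$, probe for $ux$ and $vy$ and obtain the other $j-1$ edges by draws from $V$. If no draw fails and the result is a switching, accept it with probability $(b/n)^{\ell-j}$. A trial accepts a given switching $\omega$ with probability
\begin{align*}
\phi_j(an)^{-j}(b/n)^{\ell-j}&=w(\omega)(b/n)^{\ell+1}&&\text{if $c=1$},\\
\phi_j(d_u'd_v')^{-1}(an)^{1-j}(b/n)^{\ell-j}&=w(\omega)(b/n)^{\ell}/\kappa_0&&\text{if $c=0$}.
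\end{align*}
So the accepted switching has the required distribution, and each trial succeeds with probability at least $(1-\delta)\gamma^{\ell+1}$.
\end{proof}

\begin{corollary}\label{cor:ratio}
We have $|\Omega_1|\le(2a/b)\,|\Omega_0|$.
\end{corollary}

\begin{proof}
We may assume that $\kappa_0>0$. Counting the weight of all switchings from both sides gives $(1-\delta)|\Omega_1|\le(1+\delta)\kappa_0|\Omega_0|$. Now use $\kappa_0\le a/b$ and $\delta<1/3$.
\end{proof}

\section{The procedure \unpin: definition and analysis}\label{sec:unpin}

Put $\rho=(1-\delta)/(1+\delta)$. Let the current state be $(G,S)$, where $G\in\Omega(S)$ and $S$ is short, with top pin $(e,c)$. With the notation of Section~\ref{sec:switch}, set
\begin{equation}\label{eq:alpha}
\alpha=\frac{\rho\,\kappa_{1-c}}{\kappa_c+\rho\,\kappa_{1-c}}.
\end{equation}
A \emph{switching step} proceeds as follows. A pin which is already on the stack is never pushed again.
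\begin{enumerate}
\item[(i)] With probability $\alpha$, pop the top pin and end the step.
\item[(ii)] With probability $1-\rho$, run \gauge\ on $G$. If it is run and answers ``low'', perform an \emph{f-rejection}: push the pins that it found, and end the step.
\item[(iii)] Choose a switching $\omega$ for $G$ as in Lemma~\ref{lem:switch}(b). Perform it to obtain the new current graph $G'$, and change the top pin to $(e,1-c)$.
\item[(iv)] With probability $\rho$, pop the top pin and end the step. Otherwise run \gauge\ on $G'$. If it answers ``low'', repeat (iv). If it answers ``high'', perform a \emph{b-rejection}: push the status in $G'$ of each edge of $\omega$, push the pins found in all rounds of (iv), and end the step.
\end{enumerate}
If $\kappa_0=0$ then $c=0$ and $\alpha=1$, so (ii)--(iv) are reached only when they are defined. The probes made in (iii), and those made in (ii) when there is no f-rejection, leave no pins apart from the edges of $\omega$.

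The procedure \unpin$(e)$ starts with a stack holding a single pin, on the edge $e$. It performs switching steps until the stack is empty or is no longer short. The second outcome is called an \emph{overflow}.

\subsection{Uniformity}

\begin{lemma}\label{lem:uniform}
Let $S$ be short and nonempty, and let $G$ be uniform on $\Omega(S)$. Perform one switching step. Conditional on the new stack being $S'$, the new graph is uniform on $\Omega(S')$.
\end{lemma}

\begin{proof}
If $\kappa_0=0$ then the step just pops the top pin, and $\Omega(S^-)=\Omega(S)$. Assume that $\kappa_0>0$. Place mass $1$ on each graph in $\Omega(S)=\Omega_c$, and let the step distribute this mass. We divide the ways in which the step can end into countably many classes. Each class will determine the new stack $S'$, and will put equal mass on all members of $\Omega(S')$ and none elsewhere. Summing over the classes which give $S'$ then proves the lemma.

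By the definition of $\theta$, substep (ii) is passed without rejection with probability
\[
\rho+(1-\rho)\theta(G)=\frac{f(G)}{1+\delta}.
\]
Hence a given switching $\omega$ for $G$ is performed with probability
\begin{equation}\label{eq:forward}
(1-\alpha)\cdot\frac{f(G)}{1+\delta}\cdot\frac{w(\omega)}{\kappa_cf(G)}=\frac{(1-\alpha)\,w(\omega)}{(1+\delta)\kappa_c},
\end{equation}
which does not depend on $G$. Substep (iv) ends with a pop with probability
\begin{equation}\label{eq:backward}
\frac{\rho}{\rho+(1-\rho)\theta(G')}=\frac{1-\delta}{f(G')}.
\end{equation}
(This loop is the two-coin algorithm of Gon\c{c}alves, {\L}atuszy\'nski and Roberts~\cite{GLR}.)

\smallskip\noindent\emph{No rejection.} These outcomes form one class, with $S'=S^-$. Each graph in $\Omega_c$ receives mass $\alpha$ from (i). Each switching for $G'\in\Omega_{1-c}$ leads to $G'$ from exactly one graph in $\Omega_c$. By \eqref{eq:forward}, \eqref{eq:backward} and \eqref{eq:alpha}, the mass received by $G'$ is therefore
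\[
\frac{(1-\alpha)\,\kappa_{1-c}f(G')}{(1+\delta)\kappa_c}\cdot\frac{1-\delta}{f(G')}=\frac{(1-\alpha)\rho\,\kappa_{1-c}}{\kappa_c}=\alpha.
\]

\noindent\emph{An f-rejection.} Take one class for each transcript of \gauge\ with output ``low''. The graph is unchanged, and \gauge\ is run with a probability which does not depend on $G$. The claim follows from Lemma~\ref{lem:local}.

\smallskip\noindent\emph{A b-rejection.} The whole loop in (iv), up to its final decision, is a local procedure on $G'$ which does not use $\omega$. Take one class for each walk $\omega$ and each transcript $\tau$ of this loop which can occur together in a b-rejection. The walk $\omega$ is a switching for $G'\in\Omega_{1-c}$ exactly when $G'$ agrees with the alternating pins along $\omega$. By~\eqref{eq:forward}, all such $G'$ receive equal mass through $\omega$. By Lemma~\ref{lem:local}, those which also agree with $\tau$ retain equal mass, and the others retain none. The former are precisely the members of $\Omega(S')$.
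\end{proof}

\subsection{Rejection probability and number of switching steps}

\begin{lemma}\label{lem:time}
From any starting factor, \unpin\ takes expected time $O(1)$ and overflows with probability $O(n^{-8/3})$.
\end{lemma}

\begin{proof}
Consider one step from an arbitrary state. Let $\zeta$ be the change in $|S|$, and let $Y$ be the number of probes made by \gauge\ during the step. Then
\[
-1\le\zeta\le-1+(2\ell+2)\,\mathbf 1[\text{a rejection occurs}]+Y.
\]
The probability of a rejection is at most $2(1-\rho)\le4\delta$. The expected number of calls to \gauge\ is at most
\[
(1-\rho)+\sum_{i\ge1}(1-\rho)^i\le2\delta+\frac{2\delta}{1-\delta}\le5\delta.
\]
So $\ex Y\le10\delta T$, and~\eqref{eq:constants} gives $\ex\zeta\le-1+14\delta T\le-1/2$. The number of calls has a geometric tail, so $\ex\zeta^4=O(1)$ by~\eqref{eq:cost}. The step takes expected time $O(1)$, by Lemma~\ref{lem:switch}.

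Let $N$ be the number of steps, and let $h_t$ be the size of the stack after $\min\{t,N\}$ steps. Then $0\le\ex h_t\le1-\frac12\ex\min\{t,N\}$ for all $t$. Thus $\ex N\le2$, which proves the first claim.

There is a constant $y_0\ge1$ such that, from every state and for all $y\ge y_0$,
\[
\ex(y+\zeta)^4\le y^4-2y^3+O(y^2)\le y^4.
\]
Hence $(h_t+y_0)^4$ is a nonnegative supermartingale. It exceeds $n^{8/3}$ at an overflow, so an overflow has probability at most $(1+y_0)^4n^{-8/3}$.
\end{proof}

\section{The exactly uniform sampler: \alg}\label{sec:alg}

Assume the hypotheses of Theorem~\ref{thm:general}. Decreasing $\eps$ if necessary, we take it to be rational and less than $1$. Let $\gamma=\eps/2$, take $\eta$ from Lemma~\ref{lem:key}, and put $\xi=\eta\eps/12$. Fix an even integer $K\ge1/\eta$ and let $d_0=\min\{d,K\}$. Both $d_0n$ and $(d-d_0)n$ are even. As in~\cite{GG}, we call the forbidden edges \emph{red} and the edges of $H_n$ \emph{black}.

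\subsection{Preprocessing}

The red edges will be deleted from $K_n$ in an order which keeps the host nearly regular. If $\Delta=0$ then there is nothing to do. Otherwise put $q=4\Delta$.

\begin{lemma}\label{lem:pre}
In expected time $O(\Delta n)$ we can partition the red edges into matchings $R_1,\ldots,R_q$ such that the degree $\sigma_t(x)$ of $x$ in $R_{t+1}\cup\cdots\cup R_q$ satisfies
\begin{equation}\label{eq:sigma}
\big|\sigma_t(x)-(1-t/q)\deg_{\overline{H_n}}(x)\big|\le\xi n\qquad(x\in V,\ 0\le t\le q).
\end{equation}
\end{lemma}

\begin{proof}
For each red edge in turn, try random labels from $\{1,\ldots,q\}$ until one is unused at both its ends. Each try succeeds with probability at least $1/2$. Then permute the labels uniformly at random. Now $\sigma_t(x)$ is hypergeometric, with the mean shown in~\eqref{eq:sigma}. By Hoeffding's inequality~\cite{Ho}, it violates~\eqref{eq:sigma} with probability at most $2\exp(-2\xi^2n^2/q)\le2\exp(-\xi^2n/2)$. So all the inequalities hold with probability $1-o(1)$. We check them in time $O(qn)$, and choose a new permutation if one fails.
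\end{proof}

We store the label of each red edge, the numbers $\sigma_t(x)$, and the edge of $R_t$ at $x$ when there is one. The red edges are ordered by label, and within a label by their smaller endvertex.

\subsection{The algorithm}

The procedure \expel$(e)$ is called with an empty stack. It asks whether $e\in G$. If not, it stops. If so, it pushes $(e,1)$, runs \unpin$(e)$ and asks again.

The algorithm \alg\ has three phases. If an overflow ever occurs then it restarts from Phase~0, keeping the preprocessed data.

\medskip\noindent\emph{Phase 0.} Set $H=K_n$ and $d_x=d_0$ for all $x$. Run the pairing model until it gives a simple $d_0$-regular graph $G$.

\medskip\noindent\emph{Phase 1.} For each red edge $e$ in order, run \expel$(e)$ and then delete $e$ from $H$.

\medskip\noindent\emph{Phase 2.} Concatenate $d-d_0$ copies of the list $1,2,\ldots,n$, and cut the result into consecutive pairs. For each pair $uv$ in turn:
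\begin{enumerate}
\item[(a)] If $uv$ is black, run \expel$(uv)$. If it is red, add it to $H$.
\item[(b)] Add $uv$ to $G$ and increase $d_u$ and $d_v$ by one. Push $(uv,1)$ and run \unpin$(uv)$.
\item[(c)] If $uv$ is red, run \expel$(uv)$ and then delete $uv$ from $H$.
\end{enumerate}
Finally, output $G$.

\begin{lemma}\label{lem:balanced}
Every instance which occurs in \alg\ is balanced, with
\[
a=\max_xd_x,\qquad b=\min\{n,\ \deg_H(1)-d_1+6\xi n\}.
\]
\end{lemma}

\begin{proof}
Either all $d_x$ are equal, or they lie in $\{a-1,a\}$ and $a\ge K\ge1/\eta$. This gives the first half of~\eqref{eq:degrees}.

The current host is $H=H_n\cup R$ for some graph $R$ of red edges. While Phase~1 is treating $R_t$ we have $\deg_R(x)-\sigma_t(x)\in\{0,1\}$. Since the degrees of $\overline{H_n}$ differ by at most $\xi n$, it follows from~\eqref{eq:sigma} that those of $R$ differ by at most $3\xi n+1$. This also holds in Phase~2, where $R$ has at most one edge. So the numbers $\deg_H(x)-d_x$ differ by at most $4\xi n+2\le6\xi n$, and hence lie in $[b-12\xi n,b]$. They are at least $r-d\ge\eps n$. Thus $b\ge\eps n\ge\gamma n$ and $12\xi n\le\eta b$, which gives the second half of~\eqref{eq:degrees}.

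If $R$ has maximum degree $D$ then $a+b\ge\max_x\deg_H(x)\ge r+D$. Therefore
\[
\lambda(H)\le\lambda(H_n)+D\le r-\eps n+D\le a+b-\eps n.
\]
Since $a+b\le2n$, this implies~\eqref{eq:gap}.
\end{proof}

\subsection{Uniformity and time complexity}

An \emph{attempt} is a run from Phase~0 until an output or an overflow. Its \emph{record} is the sequence of all stacks so far, together with the answers to the questions asked by \expel. We regard the preprocessed data as fixed. The record then determines the current instance and stack, the next operation, and whether the attempt has ended.

\begin{lemma}\label{lem:invariant}
After Phase~0, and after each later switching step, question or change of instance, the graph $G$ is uniform on $\Omega(S)$ conditional on the record.
\end{lemma}

\begin{proof}
A pairing conditioned to be simple gives a uniformly random regular graph, so the claim holds after Phase~0. It is preserved by a switching step, by Lemmas~\ref{lem:uniform} and~\ref{lem:balanced}.

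Suppose that \expel\ asks about $e$. If the answer is yes then the new information is exactly the pin $(e,1)$ which is pushed. If the answer is no then $G$ is uniform among the factors avoiding $e$. This answer is always followed by a change of instance, which we treat as part of the same operation. There are two cases. If $e$ is deleted from $H$, then the factors avoiding $e$ are exactly the factors of the new instance. If instead we move to (b), then adding $uv$ is a bijection from the factors of the old instance which avoid $uv$ to the factors of the new instance which contain $uv$.

The same bijection deals with (a) and the start of (b) when $uv$ is red, since every factor of the old instance then avoids $uv$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
An attempt without an overflow ends with $H=H_n$, all $d_x=d$ and an empty stack. By Lemma~\ref{lem:invariant}, its output is a uniformly random $d$-factor of $H_n$. It remains to show that an attempt takes expected time $O(dn)$ and overflows with probability $o(1)$.

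For fixed $d_0$, a pairing is simple with probability tending to $\exp((1-d_0^2)/4)$; see~\cite{BC,B}. As $d_0\le K$, Phase~0 takes expected time $O(n)$.

Consider a call of \expel$(e)$, and let $p$ be the proportion of factors of the current instance which contain $e$. By Lemma~\ref{lem:invariant}, each question has answer yes with probability $p$, conditional on the record. So the expected number of calls that it makes to \unpin\ is at most $p/(1-p)$, which is at most $2a/b$ by Corollary~\ref{cor:ratio}. In Phase~1 this is at most $p_0=2d_0/(\gamma n)$, and there are at most $\Delta n/2$ red edges. In Phase~2 it is at most $2/\gamma$, and there are at most $dn/2$ pairs. Hence an attempt calls \unpin\ $O(dn)$ times in expectation. By Lemma~\ref{lem:time}, these calls take expected time $O(dn)$ in total, and the probability of an overflow is $O(dn\cdot n^{-8/3})=o(1)$. The rest of Phase~2 takes expected time $O(dn)$.

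In Phase~1 we must avoid spending time on every red edge. For each $t$, maintain a doubly linked list of the edges of $G\cap R_t$. Treat $t=1,\ldots,q$ in turn. While list $t$ is nonempty, scan it to find its earliest edge $e$ and jump directly to \expel$(e)$. The skipped edges are absent from $G$, so this does not change the behaviour of the algorithm. The host is held implicitly, as $H_n$ together with $e$ and all later red edges. The preprocessed tables give adjacency and degrees in this host, and hence $b$, in $O(1)$ time. The same is true in Phase~2, where $H$ differs from $H_n$ by at most one edge.

To bound the scanning time, charge each $e\in R_t$ the amount $\mathbf 1[e\in G]\,|G\cap R_t|$, evaluated when the turn of $e$ comes. Given that this moment is reached, $G$ is a uniform factor of the current instance. Corollary~\ref{cor:ratio}, applied to stacks with one and two pins, gives $\pr(e\in G)\le p_0$ and $\pr(e,e'\in G)\le p_0^2$ for $e'\ne e$. So the expected charge is at most $p_0+np_0^2=O(1/n)$. Summing over the red edges, and adding $O(q)$ for moving through the lists, gives $O(\Delta)=O(n)$. This completes the proof.
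\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\le1/4$. Put $r=n-1-\Delta$. For large $n$ we have $r\ge n/2$, and~\eqref{eq:lambda} gives $r-\lambda(H_n)\ge2\eps n-2\ge\eps n$. If $d\le r/2$ then also $r-d\ge\eps n$, so Theorem~\ref{thm:general} applies.

If $d>r/2$ then \alg\ generates a uniform $(r-d)$-factor, which is the empty graph if $d=r$, and returns its complement in $H_n$. Note that $(r-d)n$ is even. This takes expected time $O(n^2)=O(dn)$.
\end{proof}

\section{Deferred analysis: estimating the number of switchings}\label{sec:deferred}

We now prove Lemma~\ref{lem:key}. In this section, implied constants depend only on $\gamma$ unless stated otherwise. In particular they do not depend on $\eta$, or on the integer $k$ introduced below.

\subsection{Reducing the range of an estimator}

We need to turn an estimator with small mean into one with small range. This is a Bernoulli factory problem, and general solutions are known~\cite{KO,NP,Hu}. We give a direct construction so that the runtime is explicit. It uses the path-counting estimator of Girshick, Mosteller and Savage~\cite{GMS}.

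\begin{lemma}\label{lem:coin}
Fix integers $L,m\ge2$ and a number $p^*<1/L$. Given a coin with unknown probability $p\le p^*$ of heads, we can produce a random $\hat p\in[0,\,1/L+1/m]$ with mean $p$. The number $N$ of tosses has an exponential tail, uniformly in $p$, and the remaining work is $O(N)$.
\end{lemma}

\begin{proof}
Start a counter at $m$. Add $L-1$ for each head and subtract $1$ for each tail, stopping when the counter reaches $0$. If $N>t$ then the first $t$ tosses include more than $(t-m)/L$ heads. Since $p^*<1/L$, the tail bound follows from Hoeffding's inequality.

If $h$ heads were seen then $N=m+Lh$. The cycle lemma~\cite[Section~6.1]{P} states that, for a sequence of $N$ integers which are at least $-1$ and have sum $-m$, exactly $m$ of the $N$ cyclic shifts first reach partial sum $-m$ at the last term. So there are $\frac mN\binom Nh$ stopped sequences with $h$ heads, all equally likely. For $h\ge1$, the same formula with the counter started at $m+L-1$ shows that $\frac{m+L-1}{N-1}\binom{N-1}{h-1}$ of them begin with a head. Thus
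\[
\hat p=\frac{(m+L-1)\,h}{m\,(N-1)}
\]
is the conditional probability, given $h$, that the first toss is a head. This is also true for $h=0$. Hence $\ex\hat p=p$. Since $N-1\ge Lh$, we have $\hat p\le1/L+1/m$.
\end{proof}

\begin{lemma}\label{lem:compress}
Let $\beta\ge1$. If $g(G)$ has a $(\beta,T_0)$-estimator and $|g(G)|\le1/6$ for all $G$, then $g(G)$ has a $(1/2,T_1)$-estimator, where $T_1$ depends only on $\beta$ and $T_0$.
\end{lemma}

\begin{proof}
Let $m$ be the least multiple of $5$ with $m\ge16\beta$. To toss a first coin, run the given estimator to obtain $Y$, and declare heads with probability $\frac12+(6Y-2)/m\in[0,1]$. This coin has bias
\[
p=\frac12+\frac{6g(G)-2}{m}\le\frac12-\frac1m.
\]
To toss a second coin, apply Lemma~\ref{lem:coin} with $L=2$ to the first coin, and declare heads with probability $\frac12+\frac1m-\hat p\in[0,1]$. This coin has bias $p'=(3-6g(G))/m\le4/m$.

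Now apply Lemma~\ref{lem:coin} with $L=m/5$ to the second coin, obtaining $\hat p'\in[0,6/m]$. The output $(3-m\hat p')/6$ lies in $[-1/2,1/2]$ and has mean $g(G)$. Two applications of~\eqref{eq:cost} bound the cost.
\end{proof}

\subsection{Estimators for matrices}

For a factor $G$ of a balanced instance, put
\[
P=A_G/a,\qquad Q=(A_H-A_G)/b.
\]
These matrices are symmetric and nonnegative, with row sums in $[1-\eta,1]$, so they have norm at most $1$. The number of $j$-walks from $x$ to $y$ is $a^jb^{j+1}\big((QP)^jQ\big)(x,y)$.

Call a matrix $M=M(G)$ \emph{$(\beta,T)$-estimable} if there is a procedure which, given $x$ and $y$, is a $(\beta,T)$-estimator for $nM(x,y)$. We use three rules.
\begin{enumerate}
\item[(R1)] If $g_i$ has a $(\beta_i,T)$-estimator for $1\le i\le m$, and the $c_i$ are given rationals, then $\sum_ic_ig_i$ has a $(\beta,T+O(m))$-estimator with $\beta=\sum_i|c_i|\beta_i$. Indeed, choose $i$ with probability $|c_i|\beta_i/\beta$, and multiply the output of the $i$th estimator by $\operatorname{sign}(c_i)\beta/\beta_i$.
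\item[(R2)] If $M$ is $(\beta,T)$-estimable and $M'$ is $(\beta',T')$-estimable, then $MM'$ is $(\beta\beta',T+T'+O(1))$-estimable. Indeed, choose $z\in V$ uniformly and multiply independent estimates of $nM(x,z)$ and $nM'(z,y)$.
\item[(R3)] If $M$ is $(\beta,T)$-estimable then $MP$ is $(\beta,T+O(1))$-estimable. Indeed, probe for a random edge $yz$ of $G$ and multiply an estimate of $nM(x,z)$ by $d_y/a$.
\end{enumerate}
Clearly $\Pi$ is $(1,O(1))$-estimable. Since $b\ge\gamma n$, one probe shows that $Q$ is $(1/\gamma,O(1))$-estimable.

Define
\[
P_\perp=(I-\Pi)P(I-\Pi),\qquad\widetilde P=\Pi+P_\perp,
\]
and define $Q_\perp$ and $\widetilde Q$ in the same way. Put $X=Q_\perp P_\perp$. Since $\Pi$ annihilates $P_\perp$ and $Q_\perp$ on both sides,
\begin{equation}\label{eq:split}
\widetilde Q\widetilde P=\Pi+X,\qquad(\widetilde Q\widetilde P)^j\widetilde Q=\Pi+X^jQ_\perp.
\end{equation}

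Let $\mu_x=d_x/a$ be the sum of row $x$ of $P$. Expanding the definition gives
\[
n(\widetilde P-P)(x,y)=\ex\,(1-\mu_x-\mu_y+\mu_z),
\]
where $z\in V$ is uniform. The expression in brackets lies in $[-\eta,2\eta]$, so $\widetilde P-P$ is $(2\eta,O(1))$-estimable. The same holds for $\widetilde Q-Q$, as the row sums of $Q$ are also determined by the instance.

Assume from now on that $\eta\le1/2$. Then $\widetilde Q$ is $(2/\gamma,O(1))$-estimable. By the three rules, multiplying an estimable matrix on the right by any of $P$, $\widetilde P$, $Q$, $\widetilde Q$ adds $O(1)$ to the cost, and multiplies the range by at most $1$, $2$, $1/\gamma$, $2/\gamma$ respectively. In particular, $X=\widetilde Q\widetilde P-\Pi$ and $Q_\perp=\widetilde Q-\Pi$ are both $(\beta,O(1))$-estimable, where we now fix $\beta=5/\gamma$.

\subsection{The main term}

Powers of $X$ need not decay quickly, as the example $H=K_n$, $G=K_{n/2,n/2}$ shows. This is why we mix switchings of different lengths. The lazy version of $X$ is a contraction for \emph{every} factor.

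\begin{lemma}\label{lem:contract}
We have $\|(I+X)/2\|^2\le1-\gamma/2$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector. Put $g=P_\perp v$ and $h=Q_\perp v$, which have norm at most $1$, and let $t=\langle v,Xv\rangle=\langle h,g\rangle$. Since $aP+bQ=A_H$, we have $\|ag+bh\|\le\lambda(H)$. If $t>0$ then $t\le\|g\|\le1$, and so
\[
\lambda(H)\ge\frac{\langle ag+bh,g\rangle}{\|g\|}=a\|g\|+\frac{bt}{\|g\|}\ge(a+b)t.
\]
By~\eqref{eq:gap}, it follows that $t\le1-\gamma$ in all cases. As $\|X\|\le1$, we obtain $\|v+Xv\|^2\le2+2t\le4-2\gamma$.
\end{proof}

Let $s$ be the least positive integer with $\beta^2(1-\gamma/2)^{s/2}\le1/6$, and define
\[
\psi(t)=t^2\Big(\frac{1+t}2\Big)^{s}.
\]

\begin{lemma}\label{lem:psi}
The matrix $\psi(X)$ is $(1/2,O(1))$-estimable.
\end{lemma}

\begin{proof}
All entries of $X$ have absolute value at most $\beta/n$, so its rows and columns have Euclidean norm at most $\beta/\sqrt n$. Writing $\psi(X)=X\,((I+X)/2)^s\,X$ and using Lemma~\ref{lem:contract}, we find that
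\[
|n\psi(X)(x,y)|\le\beta^2(1-\gamma/2)^{s/2}\le1/6.
\]
By (R1) and (R2), the matrix $\psi(X)$ is $(\beta^{s+2},O(1))$-estimable. Since $\beta$ and $s$ depend only on $\gamma$, Lemma~\ref{lem:compress} completes the proof.
\end{proof}

The use of a Bernoulli factory to separate a transition kernel from a known part is in the spirit of Lee, Doucet and {\L}atuszy\'nski~\cite{LDL}. Here it ensures that the range for $\psi(X)^k$ decays exponentially in $k$, while the cost grows linearly.

\subsection{Irregularity and invalid walks}

There are two error terms. Define
\begin{align*}
D_j&=(\widetilde Q\widetilde P)^j\widetilde Q-(QP)^jQ,\\
B_j(G;x,y,Z)&=n\big((QP)^jQ\big)(x,y)-W_j(G;x,y,Z).
\end{align*}

\begin{lemma}\label{lem:errors}
For every $j\ge1$ there is a constant $C_j$, depending only on $j$ and $\gamma$, such that
\begin{enumerate}
\item[\rm(a)] $D_j$ is $(C_j\eta,O(j))$-estimable;
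\item[\rm(b)] for $Z$ as in Lemma~\ref{lem:key}, the quantity $B_j(G;x,y,Z)$ has a $(C_jn^{-1/3},O(j^2))$-estimator.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1,\ldots,F_{2j+1}$ be the sequence $Q,P,Q,\ldots,Q$. Then
\[
D_j=\sum_{m=1}^{2j+1}F_1\cdots F_{m-1}\,(\widetilde F_m-F_m)\,\widetilde F_{m+1}\cdots\widetilde F_{2j+1}.
\]
Each product begins with $Q$ or $\widetilde Q-Q$. Building it from left to right shows that it is $(2\eta(2/\gamma)^{2j},O(j))$-estimable. Now (R1) gives (a).

For (b), note that $B_j$ is $na^{-j}b^{-j-1}$ times the number of $j$-walks from $x$ to $y$ which are not $Z$-valid. A $j$-walk is determined by its directed edges $g_i=(z_{2i-1},z_{2i})$ of $G$, for $1\le i\le j$. Let $U_m$ consist of $x$, $y$, the ends of the edges in $Z$, and the ends of $g_1,\ldots,g_{m-1}$. Then $|U_m|\le2n^{2/3}+2j+6$.

Suppose that no $g_m$ has an end in $U_m$. Then $z_1,\ldots,z_{2j}$ are distinct and lie outside $U_1$. So the walk is a path, or a cycle of length at least $3$, and each of its edges has an end outside $U_1$. It is therefore $Z$-valid. Hence every invalid walk has a least $m$ such that $g_m$ has an end in $U_m$. Call this $m$ its \emph{index}.

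The estimator chooses $m\in\{1,\ldots,j\}$ uniformly and generates $g_1,\ldots,g_j$ in turn. For $i\ne m$ it obtains $g_i$ by a draw from $V$. It obtains $g_m$ by a draw from $U_m$, reversing the direction with probability $1/2$. A given invalid walk is generated, with $m$ equal to its index, with probability
\[
\frac1j\cdot\frac1{(an)^{j-1}}\cdot\frac{\nu}{2a|U_m|},
\]
where $\nu\in\{1,2\}$ is the number of ends of $g_m$ in $U_m$. If no draw fails and the result is an invalid $j$-walk of index $m$, then the estimator outputs $na^{-j}b^{-j-1}$ divided by this probability, namely
\[
\frac{2j\,|U_m|}{\nu\,n}\Big(\frac nb\Big)^{j+1}\le C_jn^{-1/3}.
\]
Otherwise it outputs $0$. The mean is $B_j$. The set $U_m$ differs from the stored set of ends of pinned edges by $O(j)$ vertices, so all the draws and checks take $O(j^2)$ time.
\end{proof}

\subsection{Fixing the constants}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
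For a positive integer $k$, put $\ell=k(s+2)+1$ and define the numbers $\phi_j$ by
\[
t\,\psi(t)^k=\sum_{j=2}^{\ell}\phi_jt^j.
\]
They are nonnegative rationals with sum $1$. By~\eqref{eq:split}, for $i\in\{0,1\}$,
\begin{align*}
\sum_j\phi_jW_{j-i}(G;x,y,Z)-1
&=n\big(\psi(X)^kX^{1-i}Q_\perp\big)(x,y)\\
&\quad-\sum_j\phi_j\,nD_{j-i}(x,y)-\sum_j\phi_jB_{j-i}(G;x,y,Z).
\end{align*}
By Lemma~\ref{lem:psi} and (R2), the first term on the right has a $(2^{-k}\beta^2,O(k))$-estimator. Let $C=\max_{1\le j\le\ell}C_j$. By Lemma~\ref{lem:errors} and (R1), the other two terms have a $(C\eta,O(k))$-estimator and a $(Cn^{-1/3},O(k^2))$-estimator respectively. So the left side has an estimator with outputs bounded in absolute value by
\[
2^{-k}\beta^2+C\eta+Cn^{-1/3},
\]
and with cost at most $T=C'k^2$. Here $C'$ is an integer depending only on $\gamma$, which we take large enough that $T\ge2\ell+2$ for all $k$.

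Put $\delta=2^{1-k}\beta^2$. First choose $k$ so large that $\delta T\le1/30$. This fixes $C$. Next choose a positive rational $\eta\le1/2$ with $C\eta\le\delta/4$. For large $n$ we also have $Cn^{-1/3}\le\delta/4$. Applying (R1) with the bounds $\delta/2$, $\delta/4$ and $\delta/4$ gives the required $(\delta,T)$-estimator.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHU} A.~V.~Aho, J.~E.~Hopcroft and J.~D.~Ullman, \emph{The Design and Analysis of Computer Algorithms}, Addison-Wesley, 1974.

\bibitem{AGW} A.~Arman, P.~Gao and N.~Wormald, Fast uniform generation of random graphs with given degree sequences, \emph{Random Structures Algorithms} 59 (2021), 291--314.

\bibitem{BC} E.~A.~Bender and E.~R.~Canfield, The asymptotic number of labeled graphs with given degree sequences, \emph{J. Combin. Theory Ser. A} 24 (1978), 296--307.

\bibitem{B} B.~Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, \emph{European J. Combin.} 1 (1980), 311--316.

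\bibitem{CDG} C.~Cooper, M.~Dyer and C.~Greenhill, Sampling regular graphs and a peer-to-peer network, \emph{Combin. Probab. Comput.} 16 (2007), 557--593.

\bibitem{FGY} W.~Feng, H.~Guo and Y.~Yin, Perfect sampling from spatial mixing, arXiv:1907.06033.

\bibitem{FH} J.~A.~Fill and M.~L.~Huber, The randomness recycler: a new technique for perfect sampling, \emph{Proc. 41st FOCS} (2000); arXiv:math/0009242.

\bibitem{GG} P.~Gao and C.~Greenhill, Uniform generation of spanning regular subgraphs of a dense graph, \emph{Electron. J. Combin.} 26(4) (2019), P4.28.

\bibitem{GW} P.~Gao and N.~Wormald, Uniform generation of random regular graphs, \emph{SIAM J. Comput.} 46 (2017), 1395--1427.

\bibitem{GMS} M.~A.~Girshick, F.~Mosteller and L.~J.~Savage, Unbiased estimates for certain binomial sampling problems with applications, \emph{Ann. Math. Statist.} 17 (1946), 13--23.

\bibitem{GLMP} A.~G\"obel, J.~Liu, P.~Manurangsi and M.~Pappik, Perfect sampling from rapidly mixing Markov chains, arXiv:2410.00882.

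\bibitem{GLR} F.~B.~Gon\c{c}alves, K.~{\L}atuszy\'nski and G.~O.~Roberts, Barker's algorithm for Bayesian inference with intractable likelihoods, \emph{Braz. J. Probab. Stat.} 31 (2017), 732--745.

\bibitem{Ho} W.~Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{Hu} M.~Huber, Nearly optimal Bernoulli factories for linear functions, arXiv:1308.1562.

\bibitem{JS} M.~Jerrum and A.~Sinclair, Fast uniform generation of regular graphs, \emph{Theoret. Comput. Sci.} 73 (1990), 91--100.

\bibitem{KO} M.~S.~Keane and G.~L.~O'Brien, A Bernoulli factory, \emph{ACM Trans. Model. Comput. Simul.} 4 (1994), 213--219.

\bibitem{KVV} I.~Kryven, R.~Versendaal and M.~de Vries, Unified framework for asymptotically uniform iterative construction of generalised random graphs with local constraints, arXiv:2608.07239.

\bibitem{LDL} A.~Lee, A.~Doucet and K.~{\L}atuszy\'nski, Perfect simulation using atomic regeneration with application to Sequential Monte Carlo, arXiv:1407.5770.

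\bibitem{MW} B.~D.~McKay and N.~C.~Wormald, Uniform generation of random regular graphs of moderate degree, \emph{J. Algorithms} 11 (1990), 52--67.

\bibitem{NP} \c{S}.~Nacu and Y.~Peres, Fast simulation of new coins from old, \emph{Ann. Appl. Probab.} 15 (2005), 93--115.

\bibitem{O1} OpenAI, Polynomial mixing of the switch chain for every graphical degree sequence, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, A fully polynomial randomized approximation scheme for perfect matchings in general graphs, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{P} J.~Pitman, \emph{Combinatorial Stochastic Processes}, Lecture Notes in Mathematics 1875, Springer, 2006.

\bibitem{R} S.~J.~Robertson, Mixing times of switch chains via high-dimensional expansion, arXiv:2610.09506.

\end{thebibliography}

\end{document}
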